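\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\oS}{\overline{S}}
\newcommand{\oQ}{\overline{Q}}
\newcommand{\oX}{\overline{X}}
\newcommand{\bad}{\widehat{X}_{\mathrm{bad}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{claim}{Claim}[thm]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{convention}[thm]{Convention}
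\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newenvironment{claimproof}{\par\smallskip\noindent{\bf Proof of Claim:}}{\hfill$\maltese$\par\medskip}

\begin{document}
\title{Almost every likely intersection occurs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Hodge generic subvariety of a pure Shimura variety $S$. The likely intersections theorem of Eterovi\'c and Scanlon concerns the union of all special translates of a special subvariety whose intersection with $X$ is persistently likely. We prove that such intersections occur one at a time. There is a proper Zariski closed set $\Sigma\subset S$ such that every weakly special subvariety $Z\not\subseteq\Sigma$ whose intersection with $X$ is persistently likely does meet $X$. For special $Z$, one may take $\Sigma$ to be a finite union of proper special subvarieties.

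We also find the size of the intersection. Along every Zariski generic sequence of weakly special subvarieties of a given type, it is asymptotic to an explicit constant times the degree. No equidistribution is assumed, and the subvarieties may leave every compact subset of $S$.
\end{abstract}

\maketitle

\section{Introduction}

Two subvarieties $X$ and $Z$ of a variety $S$ are expected to be disjoint if $\dim X+\dim Z<\dim S$, and to meet otherwise. Let $S$ be a Shimura variety, let $X$ be Hodge generic (contained in no proper special subvariety), and let $Z$ run through the special subvarieties. The Zilber--Pink conjecture says that the exceptions to the first expectation are not Zariski dense in $X$. We prove a statement of the same shape about the second.

The right hypothesis was isolated by Eterovi\'c and Scanlon~\cite{ES}. They call an intersection \emph{persistently likely} if the dimension inequality holds in every quotient of $S$. They show that the special translates of $Z$, taken all together, then meet $X$ in a Euclidean dense set. Related density theorems are due to Baldi, Klingler and Ullmo~\cite{BKU}, Khelifa and Urbanik~\cite{KU}, and Khelifa~\cite{Kh}. Recently Baldi, Binyamini, Daw and Urbanik~\cite{BBDU} proved, in $\mathcal A_g$, that most of the points obtained from the Hecke translates of a fixed $Z$ have the expected Mumford--Tate group. These results do not say which individual $Z$ meet $X$. The theorems of Koziarz and Maubon~\cite{KM} and of Tayou and Tholozan~\cite{TT} do, but only for sequences which become equidistributed. For geometrically non-degenerate subvarieties of $\mathbb G_m^n$, Dill and Gallinaro~\cite{DG} proved that the torsion cosets which should meet $X$ and do not are contained in finitely many proper algebraic subgroups. Their theorem is the model for ours.

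Our main result, Theorem~\ref{thm:main}, holds in every pure Shimura variety. It says that \emph{the weakly special subvarieties which miss $X$, although their intersection with $X$ is persistently likely, are not Zariski dense in $S$}. Here $X$ need only be locally closed. Consequently every Zariski dense collection of persistently likely subvarieties, however sparse, meets $X$ in a Zariski dense set. We deduce this from an asymptotic B\'ezout formula, Theorem~\ref{thm:bezout}. In complementary dimension it reads
\[
\lim_{n\to\infty}\frac{\#\{\text{transverse intersections of $X$ and $Z_n$}\}}{\deg Z_n}=\int_X\theta .
\]
Here $X$ is arbitrary, $(Z_n)$ is any Zariski generic sequence of weakly special subvarieties of a fixed type, and $\theta$ is an invariant form depending only on that type.

For equidistributed sequences the lower bound in this formula is essentially that of~\cite{TT}. But a generic sequence may run off to the cusps, or accumulate on a proper real analytic subset. For instance, the principally polarized abelian varieties containing a given elliptic curve $E$ with degree $N$ form a weakly special subvariety of $\mathcal A_g$ which leaves every compact set as $j(E)\to\infty$. We show that if $X\subseteq\mathcal A_g$ is Hodge generic of dimension at least $g$, then it meets this subvariety for all $N\ge N_0(X)$ and \emph{every} $E$. Our theorems are not effective. Unlike the density theorem of~\cite{ES}, they do not cover mixed Shimura varieties or general period domains.

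The proof deforms $Z_n$ until it equidistributes, and then shows that few intersection points are lost, at infinity or through tangency, on returning to $Z_n$. The first step uses unipotent dynamics in the manner of Clozel and Ullmo~\cite{CU}. The second is algebraic. We lift the $Z_n$ to leaves of a foliation and construct a quasi-modular form which vanishes to very high order wherever a point could be lost. The dimension count behind this construction is the usual one from transcendence theory, as in Bost's work on algebraic leaves~\cite{Bo}; the work lies in carrying it out on the toroidal boundary. The outcome is analogous to the estimate for the proximity function in the second main theorem of Noguchi, Winkelmann and Yamanoi~\cite{NWY}.

Section~\ref{sec:frames} sets up the foliation, recalls the results we quote, and constructs the auxiliary form. The two theorems are stated and proved in Section~\ref{sec:existence}. Section~\ref{sec:applications} gives applications and examples.

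\section{Weakly special varieties and their frame bundles}
\label{sec:frames}

Every connected pure Shimura variety has a finite cover of the following form.

\begin{convention}
\label{conv}
The group $\bG=\prod_j\bG_j$ is an adjoint group over $\QQ$ whose $\QQ$-simple factors $\bG_j$ are noncompact over $\RR$. The symmetric space $D$ of $G=\bG(\RR)^+$ is Hermitian, $\Gamma=\prod_j\Gamma_j\le G$ is a neat arithmetic group, and $\pi:D\to S=\Gamma\backslash D$ is the quotient map. For a set $J$ of indices, $p_J:S\to S_J$ is the projection to the corresponding factors. Subvarieties are locally closed and dimensions are complex.
\end{convention}

Fix $o\in D$. Write the compact dual as $\check D=G_\CC/B$, where $B$ is the stabilizer of $o$, and let $\fg$ and $\mathfrak b$ be the Lie algebras of $G_\CC$ and $B$. Let $\mu$ be the invariant probability measure on $\Gamma\backslash G$. The canonical bundle of $S$ extends to an ample line bundle $\cL$ on the Baily--Borel compactification $S^*$. We write $\omega$ for its invariant Chern form and put $\deg Y=\int_Y\omega^{\dim Y}$.

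Every weakly special subvariety can be written as $Z=\pi(gD')$ with $g\in G$ and $D'=Ho$, where $H\le G$ is normalized by the Hodge circle at $o$, and $gHg^{-1}=\bH(\RR)^+$ for a connected semisimple $\QQ$-group $\bH$ without compact $\QQ$-factors (see~\cite{UY}).

\begin{definition}
In this situation we say that $Z$ has \emph{type} $H$. Its normalization $\widetilde Z$ is the quotient of $gD'$ by its stabilizer in $\Gamma$. For a subvariety $X\subseteq S$, we let $X\pitchfork Z$ be the set of points of $\widetilde Z$ which map to a smooth point of $X$ and at which $\widetilde Z\to S$ is transverse to $X$. A sequence of subsets of $S$ is \emph{generic} if each proper Zariski closed set contains only finitely many of its terms.
\end{definition}

Finitely many types suffice. Indeed, $G$ has finitely many conjugacy classes of connected semisimple subgroups, and the Hodge circles in the normalizer of one of them fall into finitely many conjugacy classes under that normalizer. Note also that if $Z$ contains a Hodge generic point, then $\bH$ is normal in $\bG$, so $Z$ is a fiber of some $p_J$.

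For the rest of this section fix a type $H$ and put $d=\dim D'$. Choose a smooth compactly supported function $\beta\ge0$ on $D'$, depending only on the distance to $o$, with $\beta(o)>0$ and $\int_{D'}\beta\,\omega^d=1$. The map
\[
\Pi:(\Gamma\backslash G)\times D'\to S,\qquad(\Gamma g,y)\mapsto\pi(gy),
\]
is a submersion, proper on the support of $\beta$. Regard $\mu$ as a volume form and define $\theta=\Pi_*(\beta\mu)$ by integration along the fibers. This is a $G$-invariant form of degree $2(\dim S-d)$, a normalization of the pull-push form of~\cite{TT}. For an invariant $2d$-form $\alpha$, the number $\int_S\theta\wedge\alpha$ is the constant ratio of $\alpha$ to $\omega^d$ on $D'$. Hence $\theta$ does not depend on $\beta$, and $\int_S\theta\wedge\omega^d=1$.

If $X$ is smooth of codimension $d$, let $n_X(\Gamma g)$ be the sum of $\beta(y)$ over the points $y\in D'$ at which $y\mapsto\pi(gy)$ meets $X$ transversally. This function is lower semicontinuous. The projection $\Pi^{-1}X\to\Gamma\backslash G$ is a local diffeomorphism exactly at the transverse points, and preserves orientation there. Therefore
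\begin{equation}
\label{eq:poincare}
\int_X\theta=\int_{\Gamma\backslash G}n_X\,d\mu .
\end{equation}

We use the following results on unipotent flows.

\begin{fact}
\label{fact:ratner}
Let $v$ be a unipotent one-parameter subgroup of $G$, let $g\in G$, and let $\bM$ be the smallest $\QQ$-subgroup of $\bG$ containing $gvg^{-1}$.
\begin{enumerate}[(a)]
\item The trajectory $\Gamma gv(s)$ is uniformly distributed for the homogeneous probability measure on $\Gamma\backslash\Gamma\bM(\RR)^+g$ \cite{Ra}, \cite[Proposition 3.2]{Sh}.
\item Consider a sequence of such measures, attached to $(\bM_n,g_n)$, with no $\bM_n$ in a proper parabolic $\QQ$-subgroup. After passing to a subsequence and multiplying the $g_n$ on the left by elements of $\Gamma$, it converges to a homogeneous probability measure attached to a connected $\QQ$-group $\bL$ containing every $\bM_n$ \cite{DM,MS}; see also \cite[Theorem 2.9]{DGU}.
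\end{enumerate}
\end{fact}

Let $M\le G$ be connected and semisimple without compact factors. For $g\in G$ let $\bM_g$ be the smallest $\QQ$-subgroup containing $gMg^{-1}$. Take a unipotent one-parameter subgroup of $M$ which is nontrivial in each simple factor. Its conjugates generate $M$, and there are only countably many $\QQ$-subgroups. So for almost every $M$-conjugate $v$ of it, the smallest $\QQ$-subgroup containing $gvg^{-1}$ is $\bM_g$. Let $\mu_g$ be the measure given by Fact~\ref{fact:ratner}(a). The next lemma is a variant of arguments in~\cite{CU,KM}.

\begin{lem}
\label{lem:equi}
Suppose that $M$ is normalized by the Hodge circle at $o$ and has compact centralizer in $G$. If the sequence $\pi(g_nMo)$ is generic, then $\mu_{g_n}\to\mu$.
\end{lem}

\begin{proof}
Let $\bL$ be any connected $\QQ$-group for which $L=\bL(\RR)^+$ contains a conjugate $M_1=gMg^{-1}$, and put $x=go$. The group $M_1$ lies in no proper real parabolic subgroup, since it would lie in a Levi factor and be centralized by a split torus. Hence $\bL$ is reductive.

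The points of $D$ whose Cartan involution preserves $L$ form a single $L$-orbit. Indeed, after conjugation by $L$, two such involutions agree on $L$. Their product is $\exp(\ad\eta)$ with $\ad\eta$ diagonalizable over $\RR$, so $\eta$ centralizes $L$ and must vanish. The same holds for $M_1$, where the orbit is $M_1x$. By~\cite{Mo} some Cartan involution preserves both $M_1$ and $L$. Thus the involution at $x$ preserves $L$, and $Lx$ depends only on $L$.

Write $\operatorname{Lie}L=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition at $x$. Let $\fq$ be the largest complex subspace of $\mathfrak p\subseteq T_xD$, and $\fq'$ its orthogonal complement in $\mathfrak p$. As $\fq$ is $\mathfrak k$-stable, $[\fq,\fq']\subseteq\mathfrak k$ is orthogonal to $\mathfrak k$ for the Killing form of $G$, so it is zero. But $\fq$ contains $T_x(M_1x)$, which generates $\operatorname{Lie}M_1$. Hence $\fq'$ centralizes $M_1$ and is zero. So $Lx$ is a Hermitian subdomain, and $\pi(Lx)$ is algebraic by the theorems of Baily--Borel and Borel. If $Lx=D$, then $L$ contains every noncompact factor of $G$, and $\bL=\bG$.

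Now apply Fact~\ref{fact:ratner}(b) to any subsequence of $(\mu_{g_n})$. The variety just attached to the resulting group $\bL$ contains infinitely many of the sets $\pi(g_nMo)$. Hence $\bL=\bG$.
\end{proof}

Next we recall what we need about toroidal compactifications. We only use smooth projective ones $\oS$ whose boundary $\sum E_i$ has simple normal crossings. We put $E_I=\bigcap_{i\in I}E_i$, with $E_\varnothing=\oS$.

\begin{fact}
\label{fact:tor}
\begin{enumerate}[(a)]
\item For an irreducible $X\subseteq S$ of codimension $d$, one can choose $\oS$ so that the closure $\oX$ meets each $E_I$ in codimension at least $d$ in $E_I$. It suffices to refine the fan until the tropicalization of $X$ is a union of cones \cite[Theorems 1.1 and 1.2]{Ul}.
\item The variety $\oS$ is covered by polydiscs with coordinates $(q,w)$ in which the boundary components are $q_i=0$, and $\pi^{-1}$ is given by $\exp(\sum_i(\log q_i)N_i)\psi(w)$. Here the $N_i\in\fg$ are commuting nilpotent elements and $\psi$ is holomorphic with values in $\check D$ \cite[Chapter III]{AMRT}.
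\item Whether a holomorphic map $(\Delta^*)^a\times\Delta^b\to S$ extends to a map $\Delta^{a+b}\to\oS$ depends only on its monodromy \cite[Chapter III, Theorem 7.2]{AMRT}.
\item For each invariant form $\alpha$ of degree $2p$ there is $\bar\alpha\in H^{2p}(S^*,\CC)$ such that $\int_Y\alpha\wedge\omega^j=\bar\alpha\,c_1(\cL)^j\cdot[Y^*]$ for every subvariety $Y$ of dimension $p+j$, with closure $Y^*$ in $S^*$.
\end{enumerate}
\end{fact}

For (d), write $\alpha$ as a polynomial in Chern forms of automorphic vector bundles. Their metrics are good in the sense of Mumford~\cite{Mu}, and remain so on a log resolution of $Y$. So the integral is a Chern number of the canonical extensions to $\oS$. By Goresky and Pardon~\cite{GP}, the Chern classes of these extensions are pulled back from $S^*$.

\begin{definition}
The \emph{frame bundle} of $S$ is the principal $B$-bundle
\[
Q=\Gamma\backslash\{g\in G_\CC:go\in D\}\longrightarrow S .
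\]
We write $\oQ\to\oS$ for its canonical extension~\cite{Mu}, $\oQ_I$ for the part over $E_I$, and $Q_I\subseteq\oQ_I$ for the part lying over no further $E_i$.
\end{definition}

Concretely, lift $\psi$ to $G_\CC$ and include a coordinate in $B$ among the $w$. Then $\oQ$ has charts $(q,w)$ in which
\begin{equation}
\label{eq:chart}
g=\exp\Big(\sum_i(\log q_i)N_i\Big)\psi(w).
\end{equation}
The left-invariant vector fields $\xi\in\fg$ descend to $Q$. They commute with left translations, so in a chart they have the form $\sum a_i(w)q_i\partial_{q_i}+\sum b_l(w)\partial_{w_l}$, and they frame the logarithmic tangent bundle of $\oQ$. In particular they restrict to fields on $\oQ_I$ which span the tangent bundle of $Q_I$. The bundle $\oQ$ and this $B$-equivariant framing are algebraic, by GAGA on $\oS$.

The bundle $\mathcal P=Q\times^BG_\CC=\Gamma\backslash(D\times G_\CC)$ contains $Q$ through $g\mapsto[go,g]$. The Ax--Schanuel theorem~\cite{MPT}, \cite[Theorem A]{BCFN} takes the following form.

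\begin{fact}
\label{fact:AS}
Let $\mathcal G\subseteq D$ be an irreducible analytic germ whose image lies in no proper weakly special subvariety. Then the Zariski closure of $\{[x,1]:x\in\mathcal G\}$ in $\mathcal P$ has dimension at least $\dim\mathcal G+\dim\bG$. The Zariski closure of $\{(\pi x,x):x\in\mathcal G\}$ in $S\times\check D$ has dimension at least $\dim\mathcal G+\dim S$.
\end{fact}

We now lift weakly special varieties to $Q$. Write $S=S_1\times S_2$, where $S_2$ collects the factors $\bG_j$ to which $H$ projects trivially, and decompose $B=B_1\times B_2$ accordingly. Put
\[
\widehat H=H_\CC\times B_2,\qquad R=\widehat H\cap B,
\]
with Lie algebras $\fh$ and $\fr$. Then $\dim\fh/\fr=d$. Since the Hodge circle normalizes $H$, the orbit $\check D'=\widehat Ho$ is closed in $\check D$, the group $R$ is connected, and its unipotent radical lies in that of $B$.

Let $Z=\pi(gD')$ have type $H$. From now on we allow ourselves to replace $\widetilde Z$ by a finite cover $\Lambda\backslash D'$, with $\Lambda$ of finite index in $H\cap g^{-1}\Gamma g$. All degrees and intersection numbers are then computed on the cover, which does not change their ratios. The principal $R$-bundle
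\[
\widehat Z=\Lambda\backslash\{h\in\widehat H:ho\in D'\}\longrightarrow\widetilde Z
\]
maps to $Q$ by $h\mapsto gh$, and its image is tangent to $\fh$.

This reduction of structure group extends over any normal crossings compactification of $\widetilde Z$ mapping to $\oS$. Indeed, in coordinates $u$ at a boundary point, \eqref{eq:chart} gives a local section $\exp(\sum_a(\log u_a)N'_a)\psi'(u)$ of the pullback of $\oQ$, with $\psi'$ holomorphic. The $N'_a$ are multiples of logarithms of local monodromies of $\widetilde Z$, so they lie in $\operatorname{Lie}\bH_\CC$. Hence $g^{-1}\psi'(u)o$ lies in the closed orbit $\check D'$ for all $u$, and $g^{-1}\psi'(u)b(u)\in\widehat H$ for some holomorphic $b(u)\in B$. By a \emph{model} $Z^+$ we mean a smooth projective variety with a birational morphism to such a compactification. It carries an $R$-bundle $\widehat Z^+$ mapping to $\oQ$. For a prime divisor $F\subset Z^+$, we write $\ord_F$ for the order of vanishing along its preimage $\widehat F\subset\widehat Z^+$.

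\begin{lem}
\label{lem:dense}
Let $f$ be a nonzero regular function on $Q$. The $Z$ of type $H$ for which $f$ vanishes identically on $\widehat Z$ are not Zariski dense in $S$.
\end{lem}

\begin{proof}
Let $Y\subsetneq Q$ be the common zero set of $f$ and its iterated $\fh$-derivatives. It contains the images of these $\widehat Z$, and with each point it contains the germ of its $\widehat H$-orbit. Suppose that $Y$ dominates $S$, and let $\Gamma(g_1,g_2)\in Y$ lie over a Hodge generic point $(s_1,s_2)$. The germ of $g_1H_\CC o$ at $g_1o$ is nonconstant in every factor of $S_1$. As $s_1$ is Hodge generic, Fact~\ref{fact:AS} for $S_1$ applies to it.

Let $Y_1$ be the Zariski closure of the germ of $g_1H_\CC$ in the frame bundle of $S_1$. It is stable under $H_\CC\cap B$. The points $[g_1ho,1]$ lie in the image of $Y_1\times H_\CC$ under $(y,h)\mapsto yh^{-1}g_1^{-1}$. This map is constant on the orbits of $H_\CC\cap B$, so its image has dimension at most $\dim Y_1+d$. By Fact~\ref{fact:AS}, $Y_1$ is the whole frame bundle of $S_1$. Thus $Y$ contains the preimage of $S_1\times\{s_2\}$. The possible $s_2$ are dense in $S_2$, so $Y=Q$, a contradiction.
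\end{proof}

On $\oS$, the bundle $\cL$ is big and is associated with a character of $B$. After twisting by a large power of $\cL$, the bundle associated with a faithful $B$-module is generically generated by its sections. So the regular functions on $\oQ$ separate general points. Fix a finite dimensional $B$-stable space $V\subset\cO(\oQ)$ containing $1$ and a transcendence basis. Let $V_k$ be the span of the $k$-fold products of elements of $V$. Then
\begin{equation}
\label{eq:many}
\dim V_k\gg k^{\dim\bG}.
\end{equation}

\begin{lem}
\label{lem:liouville}
Let $A$ be ample on $\oS$. There is an integer $a$ with the following property. For every $Z$ of type $H$, every model $Z^+$, and every $f\in V_k$ not identically zero on $\widehat Z$, the class $akA-\sum_F\ord_F(f)F$ on $Z^+$ is effective.
\end{lem}

\begin{proof}
Let $V'$ be the semisimplification of the $B$-module $V$, and $\mathcal V$ the bundle on $\oS$ associated with its dual. Choose $a$ so that $\mathcal V$ is a subbundle of a sum of copies of $\cO(aA)$.

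Let $\mathsf M$ be a simple submodule of the $R$-module generated by $f|_{\widehat Z^+}$. Its elements vanish along each $\widehat F$ to order at least $\ord_F(f)$. It is a subquotient of $V^{\otimes k}$, hence of $V'^{\otimes k}$. The unipotent radical of $R$ acts trivially on $V'^{\otimes k}$, so $\mathsf M$ is a direct summand. The evaluation map $\widehat Z^+\to\mathsf M^\vee$ thus gives a nonzero section of $\mathcal V^{\otimes k}$ on $Z^+$ vanishing on $\sum\ord_F(f)F$. Take a nonzero coordinate of it.
\end{proof}

Lemma~\ref{lem:liouville} bounds the vanishing of an element of $V_k$ from above. The rest of this section produces elements with a great deal of vanishing.

An \emph{arc} is a holomorphic germ $c:(\CC,0)\to\oQ$ not contained in the boundary. Let $u$ be the coordinate on $\CC$ and $\partial=u\,d/du$. In the logarithmic frame, $\partial c$ is a holomorphic function $\xi_c(u)$ with values in $\fg$. We call $c$ a \emph{leaf arc} if these values lie in $\fh$. If $m_i=\ord q_i(c)$, then $\xi_c(0)$ corresponds to $\sum m_iq_i\partial_{q_i}$ and is conjugate to $\sum m_iN_i$. Hence
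\begin{equation}
\label{eq:residue}
\xi_c(0)\text{ is nilpotent; it is zero if }c(0)\in Q,\text{ and lies outside }\mathfrak b\text{ otherwise.}
\end{equation}
For a Zariski closed $W\subseteq\oQ$, let $\lambda_W(c)$ be the order of the pullback of the ideal of $W$.

Suppose that $W$ is irreducible, with generic point in $Q_I$. We say that $W$ is \emph{transverse} if $TW+\fh=TQ_I$ at its generic point. Let $U\subseteq Q_I$ be an irreducible affine open set meeting $W$, let $\fw\subset\cO(U)$ be the ideal of $W$, and put $W'=W\smallsetminus U$. Consider an arc with $0<\lambda:=\lambda_W(c)<\infty$. Setting $q_i=0$ for $i\in I$ in a chart at $c(0)$ gives a germ $c_I$ in $\oQ_I$. It is congruent to $c$ modulo $u^\lambda$, and $\partial c_I$ is still given by $\xi_c$. Let $\kappa$ be the order of contact of $c_I$ with $\oQ_I\smallsetminus U$.

In what follows implied constants never depend on the arc. The Nullstellensatz gives $\min(\lambda,\kappa)=O(\lambda_{W'}(c))$. So for each $\delta>0$ there is a $C$ such that every such arc satisfies
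\begin{equation}
\label{eq:dichotomy}
\lambda\le C\lambda_{W'}(c)\qquad\text{or}\qquad\kappa\le\delta\lambda .
\end{equation}
Moreover, for any fixed $l\ge0$ and $\varphi\in\fw^l$, clearing denominators gives
\begin{equation}
\label{eq:order}
\ord\varphi(c_I)\ge l\lambda-O(\kappa).
\end{equation}

\begin{proposition}
\label{prop:aux}
Let $W\subseteq\oQ$ be closed, irreducible and not transverse, and let $0<\varepsilon<1$. There are an integer $k\geq 1$, a nonzero $f\in V_k$, a closed set $W'\subsetneq W$ and a constant $C$ such that every leaf arc with $\lambda_W(c)<\infty$ satisfies
\[
\lambda_W(c)\le C\lambda_{W'}(c)+\frac{\varepsilon}{k}\ord f(c).
\]
\end{proposition}

\begin{proof}
Choose $U$ so that $W\cap U$ is smooth, the $\cO(E_i)$ are trivial on $U$, and some $\xi_1,\dots,\xi_b\in\fh$ give a basis of $(TW+\fh)/TW$ at every point of $W\cap U$. By hypothesis $r=\dim U-\dim W-b\ge1$.

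The local action map from $(W\cap U)\times\widehat H$ to $U$ has constant rank, by equivariance. Near each point of $W\cap U$ its image is therefore a submanifold of codimension $r$, tangent to $\fh$, and parametrized by $(w,s)\mapsto w\exp(s_1\xi_1)\cdots\exp(s_b\xi_b)$. Let $\fa_l\subset\cO(U)$ be the ideal of functions whose restrictions to these submanifolds vanish to order $l$ along $W$. Then $\fh\,\fa_{l+1}\subseteq\fa_l$, and
\[
\fa_l=\{\varphi:\xi_1^{\alpha_1}\cdots\xi_b^{\alpha_b}\varphi\in\fw\text{ whenever }|\alpha|<l\}.
\]

For $f\in V_k$ consider the Fourier--Jacobi expansion $f=\sum_{\nu\in\mathbb N^I}f_\nu q^\nu$ in a chart, where $f_\nu$ is independent of the $q_i$ with $i\in I$. Near $E_i$ the field $q_i\partial_{q_i}$ does not depend on the chart, since it is given by the logarithm of the local monodromy. So the $f_\nu$ patch to a section of $\cO(-\sum\nu_iE_i)$ on $\oQ_I$, which we regard as a function on $U$.

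\begin{claim}
\label{claim:siegel}
For $k$ large and $m=\lceil2k/\varepsilon\rceil$, there is a nonzero $f\in V_k$ with $f_\nu\in\fa_m$ for all $|\nu|<m$.
\end{claim}
\begin{claimproof}
Let $\mathcal V_0$ be the bundle on $\oS$ associated with the dual of $V$. Then $f_\nu$ is a coordinate, in the tautological trivialization of $\mathcal V_0$ over $\oQ_I$, of a holomorphic section of $\mathcal V_0^{\otimes k}(-\sum\nu_iE_i)$ on the projective variety $E_I$. Hence it is algebraic. On a fixed smooth compactification of $U$ mapping to $E_I$, its poles have order $O(k+|\nu|)$. Each derivative $\xi_j$ raises this order by $O(1)$.

For $|\nu|,|\alpha|<m$, the restriction of $\xi^\alpha f_\nu$ to $W$ therefore lies in a space of dimension $O(m^{\dim W})$ independent of $f$. In total we impose $O(m^{|I|+b+\dim W})=O(m^{\dim\bG-r})$ linear conditions. By~\eqref{eq:many} they have a nonzero solution.
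\end{claimproof}

Fix $k$, $m$ and $f$.

\begin{claim}
\label{claim:ode}
After shrinking $U$, there is a $\delta>0$ such that each $\varphi\in\fa_m$ satisfies $\ord\varphi(c_I)\ge m\lambda-O(\kappa)$ on all leaf arcs with $\kappa\le\delta\lambda$.
\end{claim}
\begin{claimproof}
Taylor expansion in $s$ maps the $\fw$-adic filtration of $\cO(U)$ to the $s$-adic filtration of $\cO(W\cap U)[[s]]$. On associated graded rings it is surjective, and its kernel is generated by a locally free module of rank $r$ in degree one. Shrink $U$ to make this module free, and lift a basis by successive approximation. We obtain a column $\phi=(\phi_1,\dots,\phi_r)$ of elements of $\fa_{m+1}$, with independent differentials along $W$, such that $\fa_m=(\phi)+\fw^m$. By~\eqref{eq:order} it suffices to treat the $\phi_j$.

For $\xi$ in a basis of $\fh$ we have $\xi\phi\equiv a_\xi\phi\pmod{\fw^m}$ for some matrix $a_\xi$ over $\cO(U)$. Define $\Phi:\fg\to\cO(U)^r$ by $\Phi(\eta)=\eta\phi$. As a matrix it has a right inverse modulo $\fw$. Since $\xi\eta\phi=\eta\xi\phi+[\xi,\eta]\phi$ and $m\ge2$, we have $\xi\Phi\equiv a_\xi\Phi+\Phi\ad\xi\pmod\fw$. Pulling back along $c_I$ gives, for a matrix $a$ over $\CC((u))$,
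\[
\partial\phi=a\phi+\rho,\qquad\partial\Phi=a\Phi+\Phi\ad\xi_c+\rho',
\]
where $\ord\rho\ge m\lambda-O(\kappa)$ and $\ord\rho'\ge\lambda-O(\kappa)$.

For small $\delta$, both $\Phi$ and a right inverse of it have order at least $-O(\kappa)$. So the lattice $\Phi(\fg[[u]])$ equals $T\,\CC[[u]]^r$ for a matrix $T$ with $\ord T^{\pm1}\ge-O(\kappa)$. Put
\[
\phi_0=T^{-1}\phi,\qquad\Phi_0=T^{-1}\Phi,\qquad a_0=T^{-1}aT-T^{-1}\partial T .
\]
These satisfy the same two equations, with errors $T^{-1}\rho$ and $T^{-1}\rho'$. For small $\delta$, both $T^{-1}\rho'$ and $\phi_0$ have positive order. As $\Phi_0$ maps $\fg[[u]]$ onto $\CC[[u]]^r$, the second equation shows that $a_0$ has no pole and that
\[
a_0(0)\Phi_0(0)=-\Phi_0(0)\ad\xi_c(0).
\]
By~\eqref{eq:residue}, $a_0(0)$ is nilpotent. So $l-a_0(0)$ is invertible for every integer $l>0$, and
\[
\ord\phi_0=\ord(\partial\phi_0-a_0\phi_0)=\ord T^{-1}\rho\ge m\lambda-O(\kappa).
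\]
Multiplying by $T$ gives the claim.
\end{claimproof}

We have $f(c)=\sum_\nu f_\nu(c_I)q(c)^\nu$ and $\ord q_i(c)\ge\lambda$ for $i\in I$. The terms with $|\nu|\ge m$ thus have order at least $m\lambda$. For the finitely many other terms, changing the trivialization of $\cO(-\sum\nu_iE_i)$ costs $O(\kappa)$, so the two claims give order at least $m\lambda-O(\kappa)$. If $\kappa\le\delta\lambda$ with $\delta$ small, it follows that $\ord f(c)\ge m\lambda/2\ge k\lambda/\varepsilon$. The remaining arcs are covered by~\eqref{eq:dichotomy}.
\end{proof}

\section{Existence of special intersections}
\label{sec:existence}

We keep Convention~\ref{conv}. Up to finite covers, the surjective morphisms of Shimura varieties with source $S$ are the $p_J$. The condition of~\cite{ES}, applied to finite covers of $S$, therefore reads as follows.

\begin{definition}
The intersection of $X$ with a weakly special subvariety $Z$ is \emph{persistently likely} if $\dim p_J(X)+\dim p_J(Z)\ge\dim S_J$ for every $J$.
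\end{definition}

For given $X$ this depends only on the type of $Z$. Here is our main theorem.

\begin{thm}
\label{thm:main}
Let $X\subseteq S$ be an irreducible Hodge generic subvariety. There are a proper Zariski closed set $\Sigma\subset S$ and a constant $c>0$ with the following property. If $Z\not\subseteq\Sigma$ is weakly special and its intersection with $X$ is persistently likely, then $X\cap Z\ne\varnothing$, and in fact
\[
\deg(X\pitchfork Z)\ge c\deg Z .
\]
If only special $Z$ are considered, $\Sigma$ may be taken to be a finite union of proper special subvarieties.
\end{thm}

By passing to a finite cover, the assertion $X\cap Z\neq\varnothing$ extends to every connected pure Shimura variety. We deduce the theorem from the following formula, in which nothing is assumed about the position of $X$.

\begin{thm}
\label{thm:bezout}
Let $(Z_n)$ be a generic sequence of weakly special subvarieties of type $H$ and dimension $d$. Let $X\subseteq S$ be irreducible with $e=\dim X+d-\dim S\ge0$. Then
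\[
\lim_{n\to\infty}\frac{\deg(X\pitchfork Z_n)}{\deg Z_n}=\int_X\theta\wedge\omega^e .
\]
The limit is positive if and only if some translate $gD'$, $g\in G$, meets $\pi^{-1}X$ transversally at a smooth point.
\end{thm}

\begin{proof}
After a reduction, we compare $\deg(X\pitchfork Z)$ with an intersection number $\sigma(Z)$ which also counts the points lost at infinity or through tangency. Claim~\ref{claim:loss} says that the loss is negligible. Claims~\ref{claim:deform} and~\ref{claim:lower} bound $\sigma(Z)$ from below. The upper bound will then follow from the lower one.

\begin{claim}
We may assume that $X$ is smooth of codimension $d\ge1$.
\end{claim}
\begin{claimproof}
If $d=0$, then $X$ is open and the theorem is clear. Removing the singular locus of $X$ changes nothing. Cut $X$ by $e$ very general sections of a very ample power $\cL^k$. By Bertini's theorem and Fact~\ref{fact:tor}(d), this multiplies the integral and each of the countably many numbers $\deg(X\pitchfork Z_n)$ by $k^e$. Very general sections are dense, so if $X$ has a transverse point on a translate of $D'$ we can arrange that the section has one too. The converse is clear. Now treat each component of the section separately.
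\end{claimproof}

The criterion for positivity now follows from~\eqref{eq:poincare}, since $n_X$ is lower semicontinuous and $H$ is transitive on $D'$.

Choose $\oS$ as in Fact~\ref{fact:tor}(a). Let $\widehat X\subset\oQ$ be the preimage of $\oX$. Let $\bad\subseteq\widehat X$ be the complement of the set of points which lie over $X$ and at which $\fh$ is transverse to $\widehat X$. It is Zariski closed and $R$-stable.

\begin{claim}
\label{claim:transverse}
Let $W\subseteq\widehat X$ be closed, irreducible and transverse. There are a closed set $W'\subsetneq W$ and a constant $C$ such that $\lambda_W(c)\le C\lambda_{W'}(c)$ for every leaf arc with $c(0)\in\bad$ and $\lambda_W(c)<\infty$.
\end{claim}
\begin{claimproof}
Use the notation of~\eqref{eq:dichotomy}, and let $\xi_1,\dots,\xi_d$ span a complement of $\fr$ in $\fh$. The image of $W$ in $E_I$ has codimension at least $d$, by the choice of $\oS$. Since $W$ is transverse and $\fr$ is vertical, the codimension is exactly $d$. For $U$ small there are thus $\varphi_1,\dots,\varphi_d\in\fw$, pulled back from $E_I$, for which the matrix $(\xi_i\varphi_j)$ is invertible on $U$. If $I=\varnothing$, it also follows that $W\not\subseteq\bad$, and we take $U$ disjoint from $\bad$.

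By~\eqref{eq:dichotomy} it suffices to exclude $\kappa\le\delta\lambda$ for small $\delta$. Suppose that this holds, and write $\xi_c=\sum x_i\xi_i+\xi'$ with $\xi'$ taking values in $\fr$. Then $\partial(\varphi_j(c_I))=\sum_ix_i\cdot(\xi_i\varphi_j)(c_I)$, and \eqref{eq:order} gives
\[
\ord x_i\ge\lambda-O(\kappa)\ge\lambda/2 .
\]
Hence $\xi_c(0)\in\mathfrak b$. By~\eqref{eq:residue}, $c(0)\in Q$, so $I=\varnothing$ and $\xi_c(0)=0$. The arc $c$ solves the regular differential equation $dc/du=\xi_c/u$. It therefore agrees to order at least $\lambda/2$ with the solution of $dc'/du=\xi'/u$ starting at $c(0)$. That solution stays in $c(0)R\subseteq\bad$, which is disjoint from $U$. So $\kappa\ge\lambda/2$, a contradiction.
\end{claimproof}

Fix a very ample $A$ on $\oS$ such that $\mathcal I_{\oX}(A)$ is globally generated. Some multiple of the big and nef class $\cL$ is the sum of $A$ and an effective divisor. Discard the finitely many $Z_n$ contained in this divisor or in $\oX$. For $Z=Z_n$ we then have $A^d\cdot Z=O(\deg Z)$.

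Choose a model $Z^+$ which is the ordinary blow-up over each point of the finite set $X\pitchfork Z$, and on which $\mathcal I_{\oX}$ pulls back to the ideal of a divisor $\Xi$. Both $A$ and $A-\Xi$ are nef on $Z^+$. Put
\[
\Theta=\sum_{i=0}^{d-1}A^i(A-\Xi)^{d-1-i},\qquad\sigma(Z)=\Xi\cdot\Theta=A^d-(A-\Xi)^d .
\]
The class $\Theta$ is nonnegative on effective divisors, and $A\cdot\Theta\le dA^d=O(\deg Z)$. The number $\sigma(Z)$ depends on $X$ only through $\oX$.

\begin{claim}
\label{claim:loss}
We have $\#(X\pitchfork Z_n)=\sigma(Z_n)-o(\deg Z_n)$.
\end{claim}
\begin{claimproof}
The exceptional divisor over a point of $X\pitchfork Z$ contributes exactly $1$ to $\Xi\cdot\Theta$. Call the other components $F$ of $\Xi$ \emph{bad}. For these, $\widehat F$ maps into $\bad$. For a closed set $W\subseteq\widehat X$ put
\[
s_n(W)=\sum_{F\text{ bad}}\ord_F(\mathcal I_W)\,F\cdot\Theta .
\]
Then $\sigma(Z_n)-\#(X\pitchfork Z_n)=s_n(\widehat X)$. We prove $s_n(W)=o(\deg Z_n)$ by Noetherian induction on $W$. As $s_n$ is subadditive for unions, we may take $W$ irreducible.

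A general germ of a curve in $\widehat Z^+$ transverse to $\widehat F$ maps to a leaf arc with origin in $\bad$. It computes $\ord_F$ for any finitely many given ideals and functions. If $W$ is transverse, Claim~\ref{claim:transverse} therefore gives $s_n(W)\le Cs_n(W')$, and we are done by induction.

Otherwise fix $\varepsilon$, and take $k,f,W',C$ from Proposition~\ref{prop:aux}. By Lemma~\ref{lem:dense}, $f$ is not identically zero on $\widehat Z_n$ for large $n$. Lemma~\ref{lem:liouville} then yields
\[
s_n(W)\le Cs_n(W')+\frac\varepsilon k\sum_F\ord_F(f)\,F\cdot\Theta\le Cs_n(W')+\varepsilon a\,A\cdot\Theta .
\]
By induction $\limsup s_n(W)/\deg Z_n=O(\varepsilon)$, with a constant independent of $\varepsilon$. Let $\varepsilon\to0$.
\end{claimproof}

We now deform $Z=\pi(gD')$. Let $H'$ be the product of the noncompact simple factors of $H$. Its centralizer in $G$ is reductive and normalized by the Hodge circle at $o$. The connected center of this centralizer commutes with the circle, so it is compact. Let $H''$ be the product of the noncompact simple factors of the centralizer. Then $M=H'H''$ satisfies the hypotheses of Lemma~\ref{lem:equi}, and $H$ normalizes $M$. We have $Mo=D'\times D''$ as complex manifolds, where $D''=H''o$. The group $H$ acts on this product by $h(y,t)=(hy,\tau(h)t)$, where $\tau$ maps $H$ onto a compact group $K''$ fixing $o$.

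For $t\in D''$ define $\iota_t:D'\to S$ by $\iota_t(y)=\pi(g(y,t))$. These maps induce a holomorphic map
\[
\iota:\mathcal Z=\Lambda\backslash(D'\times D'')\to S .
\]
Decompose $\bH$ into its $\QQ$-isotropic and $\QQ$-anisotropic factors, and shrink $\Lambda$ to a corresponding product $\Lambda_1\times\Lambda_2$ acting on $D'=D'_1\times D'_2$. An isotropic $\QQ$-simple group has no compact real factor, so $\tau(\Lambda_1)=1$. Thus $\mathcal Z=\mathcal Z_1\times\mathcal Z_2$, where $\mathcal Z_1=\Lambda_1\backslash D'_1$ is quasi-projective and $\mathcal Z_2=\Lambda_2\backslash(D'_2\times D'')$ is proper over $K''\backslash D''$. Choose a normal crossings compactification $\overline{\mathcal Z}_1$ over which the restriction of $\iota$ to one slice extends to $\oS$. By Fact~\ref{fact:tor}(c), $\iota$ extends to $\overline{\mathcal Z}=\overline{\mathcal Z}_1\times\mathcal Z_2\to\oS$.

Choose continuous functions $\chi_j\ge0$ on $D'_j$ whose $\Lambda_j$-translates sum to $1$, with $\chi_2$ compactly supported, and put $\chi=\chi_1\chi_2$. Let $\mathcal T(t)\subset D'$ be the set of points at which $\iota_t$ meets $X$ transversally. With $dk$ the Haar probability measure on $K''$, put
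\[
i(t)=\int_{K''}\sum_{y\in\mathcal T(kt)}\chi(y)\,dk .
\]

\begin{claim}
\label{claim:deform}
For every $t\in D''$ we have $i(t)\le\sigma(Z)$.
\end{claim}
\begin{claimproof}
Let $s$ and $s'$ be bases of the sections of $\mathcal I_{\oX}(A)$ and $\cO(A)$. For $\varepsilon\ge0$ put $\omega_\varepsilon=dd^c\log(|s|^2+\varepsilon^2|s'|^2)$. For $\varepsilon>0$ this is a smooth semipositive form on $\oS$, normalized to have class $A$. The form $\omega_0$ is defined off $\oX$ and becomes smooth on the blow-up of $\oX$. Set
\[
m_\varepsilon(t)=\int_{K''}\int_{D'}\chi\,\iota_{kt}^*\omega_\varepsilon^d\,dk,
\]
omitting the preimage of $\oX$ when $\varepsilon=0$. Then $m_0(o)=(A-\Xi)^d$, and $m_\varepsilon(o)=A^d$ for $\varepsilon>0$.

Let $\eta$ be a $K''$-invariant compactly supported form of top degree on $D''$. It descends to a compactly supported form on $\overline{\mathcal Z}$, and
\[
\int_{D''}m_\varepsilon\eta=\int_{\mathcal Z}\iota^*\omega_\varepsilon^d\wedge\eta .
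\]
If $\int\eta=0$, then $\eta=d\eta'$ with $\eta'$ again invariant and compactly supported. The right side then vanishes by Stokes' theorem on $\overline{\mathcal Z}$, or on its blow-up along $\iota^{-1}\oX$ when $\varepsilon=0$. Hence each $m_\varepsilon$ is constant almost everywhere. For $\varepsilon>0$ it is continuous, so it is identically $A^d$. Let $\bar m$ be the almost everywhere value of $m_0$. By Fatou's lemma $m_0$ and $i$ are lower semicontinuous. In particular $m_0(o)\le\bar m$.

As $\varepsilon\to0$, we have $\omega_\varepsilon\to\omega_0$ off $\oX$. At a point of $\mathcal T(t)$ the pullback of $s$ vanishes and has injective differential. Rescaling coordinates there by $\varepsilon$, the form $\iota_t^*\omega_\varepsilon$ tends to a Fubini--Study form on $\CC^d$, so $\iota_t^*\omega_\varepsilon^d$ concentrates mass at least $1$ at that point. Fatou's lemma gives $m_0(t)+i(t)\le A^d$ for all $t$. Thus $i\le A^d-\bar m$ almost everywhere, hence everywhere, and $A^d-\bar m\le A^d-m_0(o)=\sigma(Z)$.
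\end{claimproof}

\begin{claim}
\label{claim:lower}
We have $\liminf\sigma(Z_n)/\deg Z_n\ge\int_X\theta$.
\end{claim}
\begin{claimproof}
Write $\beta(y,y')$ for $\beta$ regarded as a function of the distance between $y$ and $y'$. For $h''\in H''$, $t=h''o$ and $h\in H$, we have $n_X(\Gamma ghh'')=\sum_{y'\in\mathcal T(\tau(h)t)}\beta(ho,y')$. The map $h\mapsto(ho,\tau(h))$ sends Haar measure to a multiple of $\omega^d\times dk$. So for the probability measure $dh$ on $\Lambda\backslash H$,
\[
\int_{\Lambda\backslash H}n_X(\Gamma ghh'')\,dh=\frac1{\deg Z}\int_{K''}\int_{D'}\chi(y)\sum_{y'\in\mathcal T(kt)}\beta(y,y')\,\omega^d(y)\,dk .
\]
Insert $1=\sum_{\gamma\in\Lambda}\chi(\gamma y')$ and change variables by $\gamma$. This replaces $\chi(y)$ by $\chi(y')$, so the right side equals $i(t)/\deg Z$. Since $dh$ is $H'$-invariant, Claim~\ref{claim:deform} gives
\begin{equation}
\label{eq:average}
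\frac{\sigma(Z)}{\deg Z}\ge\int_{\Lambda\backslash H}n_X(\Gamma ghx)\,dh\qquad\text{for all }x\in M .
\end{equation}

Choose a unipotent one-parameter subgroup $v$ of $M$ for which $\bM_g$ is the smallest $\QQ$-group containing $gvg^{-1}$. As $H$ normalizes $M$, the same holds for $hvh^{-1}$ when $h\in H$ is outside a countable union of proper analytic subsets. Also $\bH\le\bM_g$, because $\bH$ has no compact $\QQ$-factor. By Fact~\ref{fact:ratner}(a), the trajectory $\Gamma ghv(s)$ is therefore uniformly distributed for $\mu_g$, for almost every $h$.

Take $x=v(s)$ in~\eqref{eq:average}, average over long intervals of $s$, and apply Fatou's lemma. Since $n_X$ is nonnegative and lower semicontinuous, we get $\sigma(Z)/\deg Z\ge\int n_X\,d\mu_g$. Finally, if $Z_n=\pi(g_nD')$, then the sets $\pi(g_nMo)\supseteq Z_n$ form a generic sequence. So $\mu_{g_n}\to\mu$ by Lemma~\ref{lem:equi}, and the claim follows from~\eqref{eq:poincare}.
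\end{claimproof}

Claims~\ref{claim:loss} and~\ref{claim:lower} show that
\begin{equation}
\label{eq:liminf}
\liminf_{n\to\infty}\frac{\#(X\pitchfork Z_n)}{\deg Z_n}\ge\int_X\theta
\end{equation}
for every smooth irreducible $X$ of codimension $d$.

For the upper bound, take $k$ large and choose $d$ general sections of $\cL^k$ on $S^*$ vanishing on $X$. By Bertini's theorem their zero scheme has pure codimension $d$, is generically reduced, and has no component in the boundary. Choose dense open subsets $X_0\subseteq X$, $X_1,\dots,X_l$ of its components, lying in $S$ and in the smooth locus of the scheme. The points of the sets $X_j\pitchfork Z$ are distinct nondegenerate zeros of our sections on $\widetilde Z$. By B\'ezout's theorem and Fact~\ref{fact:tor}(d),
\[
\sum_j\frac{\#(X_j\pitchfork Z_n)}{\deg Z_n}\le k^d=k^d\int_S\theta\wedge\omega^d=\sum_j\int_{X_j}\theta .
\]
Since~\eqref{eq:liminf} holds for each $X_j$, each term on the left converges to the corresponding term on the right. By Claim~\ref{claim:loss}, the counts for $X_0$ and $X$ differ by $o(\deg Z_n)$.
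\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As finitely many types suffice, we may fix a persistently likely type $H$. We first find one transverse translate of $D'$. This is the step carried out in~\cite{ES,KU}, and we include a short version of it.

Choose $x\in D$ over a smooth point of $X$ which is Hodge generic and at which every $p_J|_X$ has maximal rank. Write $x=go$, and let $\mathcal G$ be a component of the germ of $\pi^{-1}X\cap gD'$ at $x$. Let $J$ be the set of factors on which $\mathcal G$ is constant. Since $x$ is Hodge generic, Fact~\ref{fact:AS} applies to $\mathcal G$ in the fiber of $p_J$. The graph of $\pi$ over $\mathcal G$ lies in the product of a fiber of $p_J|_X$ and a fiber of $p_J|_{g\check D'}$. Hence
\[
\dim\mathcal G+\dim S-\dim S_J\le(\dim X-\dim p_JX)+(d-\dim p_JD').
\]
Persistent likelihood gives $\dim\mathcal G\le\dim X+d-\dim S$, so the intersection is proper at $x$. A proper intersection of complex submanifolds survives small changes of $g$, and by Sard's theorem it is transverse for almost all $g$.

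Thus the limit in Theorem~\ref{thm:bezout} is positive; call it $2c$. Suppose that the $Z$ of type $H$ with $\deg(X\pitchfork Z)<c\deg Z$ were Zariski dense. Then so would be a countable subfamily. Its members, and the Zariski closures of all their unions, are defined over one countable field. Avoiding in turn the countably many proper closed sets defined over that field, we would obtain a generic sequence contradicting Theorem~\ref{thm:bezout}. So we may take $\Sigma$ to be the Zariski closure of the union of these $Z$.

If we use only special $Z$, then special points are dense in $\Sigma$. By the Andr\'e--Oort theorem~\cite{PST}, $\Sigma$ is then a finite union of special subvarieties.
\end{proof}

\begin{remark}
Hodge genericity served only to produce one transverse translate. For an arbitrary irreducible $X$ and each type $H$, either no weakly special subvariety of type $H$ meets $X$ transversally, or every one outside a proper Zariski closed set does.
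\end{remark}

\section{Applications}
\label{sec:applications}

\subsection{The Zilber--Pink conjecture}

Let $X$ be Hodge generic. The Zilber--Pink conjecture for the varieties $p_J(X)$ provides a dense open subset $X^\circ\subseteq X$ which meets a special subvariety only if the intersection is persistently likely. Theorem~\ref{thm:main}, applied to $X^\circ$, supplies the converse. Granting the conjecture, a special subvariety not contained in a certain finite union of proper special subvarieties therefore meets $X^\circ$ \emph{if and only if} the intersection is persistently likely.

\subsection{Simple Shimura varieties}

When $\bG$ is $\QQ$-simple, persistent likelihood is a single inequality, and the weakly special exceptions can be described too.

\begin{proposition}
\label{prop:simple}
Let $S$ be a connected Shimura variety with $\QQ$-simple adjoint group, and let $X\subseteq S$ be irreducible and Hodge generic. The positive dimensional weakly special subvarieties $Z$ with $\dim X+\dim Z\ge\dim S$ and $X\cap Z=\varnothing$ lie in finitely many proper special subvarieties.
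\end{proposition}

\begin{proof}
They lie in the set $\Sigma$ of Theorem~\ref{thm:main}. By~\cite[Proposition 6.3]{DR} and~\cite{MPT}, there are finitely many Shimura subdata with a splitting $D_1\times D_2$ such that each maximal weakly special subvariety of $\Sigma$ has the form $\pi(D_1\times\{t\})$. If $0<\dim D_1<\dim S$, then the special subvariety $\pi(D_1\times D_2)$ is proper, by simplicity.
\end{proof}

\begin{proposition}
Let $g\ge2$ and let $X\subseteq\mathcal A_g$ be irreducible and Hodge generic with $\dim X\ge g$. There is an $N_0$ such that, for every $N\ge N_0$ and every complex elliptic curve $E$, some member of $X$ contains $E$ as an abelian subvariety on which the polarization has degree $N$.
\end{proposition}

\begin{proof}
Gluing $E$ to an abelian variety with a polarization of type $(1,\dots,1,N)$ gives a point of $\mathcal A_g$ containing $E$ with degree $N$. Let $P\subset\QQ^{2g}$ be the homology of $E$; it determines $N$. The orbit of our point under the real points of $\bH=\operatorname{Sp}(P^\perp)$ gives a weakly special subvariety of codimension $g$, all of whose members contain $E$ with degree $N$.

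Suppose that it misses $X$. By Proposition~\ref{prop:simple}, up to $\operatorname{Sp}_{2g}(\mathbb Z)$-conjugacy, $\bH$ lies in one of finitely many connected semisimple groups $\bM\subsetneq\operatorname{Sp}_{2g}$. The isotypic decomposition of $\mathfrak{sp}_{2g}$ under $\bH$ is
\[
\mathfrak{sp}(P^\perp)\oplus\mathfrak{sp}(P)\oplus(P^\perp\otimes P).
\]
The algebra $\operatorname{Lie}\bM$ meets the last summand in a space $P^\perp\otimes P_0$ on which the trace form is nondegenerate. So $P_0$ is $0$ or $P$. The second case is impossible because $P^\perp\otimes P$ generates $\mathfrak{sp}_{2g}$. Hence $\bH$ is normal in $\bM$. This leaves finitely many possibilities for $P$, and so for $N$.
\end{proof}

\subsection{Modular varieties}

Let $X\subseteq Y(1)^n=\mathbb A^n$ be irreducible and Hodge generic. Theorem~\ref{thm:main} gives a finite list of equations $\Phi_N(x_i,x_j)=0$ with $i\ne j$, and $x_i=\alpha$ with $\alpha$ a singular modulus, with the following property. If none of them holds identically on a special subvariety $Z$, and $\dim p_JX+\dim p_JZ\ge\#J$ for all $J$, then $Z$ meets $X$.

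The curve $xy=1$ in $Y(1)^2$ shows the limits of such statements. It misses the special curve $x=0$, so the exceptional set cannot be omitted even for closed $X$. Also, each bounded open subset of it misses all but finitely many of the special curves $x=j(m\sqrt{-1})$, which form a generic sequence. So the Zariski open subsets of $X$ to which Theorem~\ref{thm:main} applies cannot be replaced by Euclidean open subsets, and the points counted in Theorem~\ref{thm:bezout} need not equidistribute.

\end{document}
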